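# The supersymmetry gap of eleven-dimensional supergravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a background of eleven-dimensional supergravity with at least 27 linearly independent Killing spinors has 32 of them. Michelson's plane wave has exactly 26, so the submaximal number of supersymmetries is 26. The proof uses no ansatz for the metric or the four-form and no classification of orbits of four-forms or of spinor subspaces.

## 1. Introduction

A *background* of eleven-dimensional supergravity is a connected, oriented and time-oriented Lorentzian spin 11-manifold $(M,g)$ with a closed 4-form $F$ such that $d{*F}+\frac12F\wedge F=0$ and

$$\operatorname{Ric}(v,w)=\tfrac12\langle\iota_vF,\iota_wF\rangle-\tfrac16|F|^2\langle v,w\rangle. \tag{1}$$

Its *Killing spinors* are the parallel sections of the connection

$$D_v=\nabla_v-\beta_v,\qquad \beta_v=\tfrac1{24}(vF-3Fv)=\tfrac16\iota_vF-\tfrac1{12}v\wedge F \tag{2}$$

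on the real spinor bundle, which has rank 32. Let $N$ be the dimension of the space of Killing spinors.

Kruglikov, Santi and The [KST] bound the symmetry superalgebra of a filtered supergeometry by its Tanaka–Weisfeiler prolongation. For the super-Poincaré structures underlying this theory, the odd part of their bound is 32 [KST, §5.3]. They also point to filtered deformations as the route to submaximally symmetric models. In supergravity, the submaximal question is the *supersymmetry gap problem*: what is the largest value $N<32$ that occurs?

The best previous results are as follows.

* Backgrounds with $N=32$ are locally isometric to Minkowski space, $AdS_4\times S^7$, $AdS_7\times S^4$ or the Kowalski-Glikman wave (Figueroa-O'Farrill and Papadopoulos [FP]).
* The value $N=31$ does not occur [GGPR1, FG], and neither does $N=30$ (Gran, Gutowski and Papadopoulos [GGP]).
* There is a plane wave with $N=26$ (Michelson [Mi]). That paper also excludes 28 and 30 within two families of symmetric plane waves.
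* If $N>26$ and $F$ has Euclidean support of dimension at most 6, the background is locally maximally supersymmetric (Di Bella, de Graaf and Santi [DGS], 2026).

The values 27, 28 and 29 remained open; see [FS2, DGS]. We exclude all three.

**Theorem.** *If a background of eleven-dimensional supergravity has $N\ge27$, then $N=32$. Consequently, the largest value of $N$ below 32 is exactly 26.*

The proof does not use the earlier results for $N=30,31$. As in [FS2, Sa, DGS], we study the isotropy algebra $\mathfrak h$ of the Killing vector fields generated by Killing spinors.

The main new tool is a rigidity statement, Proposition 5. It says that an infinitesimal symmetry of the Dirac current, defined only on a subspace of codimension at most 5, is the restriction of an element of the degree-zero Tanaka prolongation $\mathfrak{so}(1,10)\oplus\mathbb R$.

It follows that every $\mathfrak h$-fixed vector gives an algebraic equation for the Killing spinors. This is the dilatino equation of a Kaluza–Klein reduction. Dilatino equations were used to constrain near-maximal type IIB backgrounds in [GGPR2]. Combined with (1), our equation leaves only plane waves and certain products. We treat these in Sections 5 and 7, and global quotients in Section 8.

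## 2. Conventions and known facts

We use the conventions of [GP]. The space $V=\mathbb R^{1,10}$ has mostly plus signature and an orthonormal basis $e_0,\dots,e_{10}$. It acts on $S=\mathbb R^{32}$ with $v^2=\langle v,v\rangle$. The matrix $e_0$ is skew and the other $e_i$ are symmetric. Forms act by Clifford multiplication, written as juxtaposition.

The Dirac current is the symmetric bilinear map $\kappa:S\times S\to V$ given by
$$\langle\kappa(s,t),v\rangle=s^Te_0vt.$$
For $A\in\mathfrak{so}(V)$, let $\sigma(A)$ be the bivector with $[\sigma(A),v]=Av$. Then $2\kappa(\sigma(A)s,s)=A\kappa(s,s)$.

For an $n\times n$ matrix put $\|T\|^2=\frac1n\operatorname{tr}T^TT$. The Clifford monomials of degree at most 5 are orthonormal in $\operatorname{End}S$.

### Null frames

Put
$$\xi=\tfrac12(e_{10}-e_0),\qquad \eta=e_{10}+e_0,\qquad E=\operatorname{span}(e_1,\dots,e_9).$$
Then $\langle\xi,\eta\rangle=1$. With $\Delta=\ker\eta\subset S$ we have $S=\Delta\oplus\xi\Delta$. The symmetric operator $\tau=\xi\wedge\eta$ equals $-1$ on $\Delta$ and $+1$ on $\xi\Delta$.

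The space $\Delta\cong\mathbb R^{16}$ is an irreducible Clifford module for $E$. The monomials of degree at most 4 are orthonormal in $\operatorname{End}\Delta$. Those of degrees 2 and 3 are skew and the others are symmetric.

Define $q:\Delta\times\Delta\to E$ by $\langle q(\chi,\psi),x\rangle=\chi^Tx\psi$. For $s=\chi+\xi\psi$,

$$\kappa(s,s)=|\chi|^2\eta-2q(\chi,\psi)-2|\psi|^2\xi. \tag{3}$$

For a unit vector $v\in E$, let $\Delta_v=\ker(v-1)$, which has dimension 8. We use two standard facts [Ha].

* $\mathrm{Spin}(9)$ is transitive on the unit sphere of $\Delta$. Hence each $\chi\neq0$ lies in exactly one $\Delta_v$, and $q(\chi,\chi)=|\chi|^2v$.
* The spaces $v^\perp\subset E$, $\Delta_v$ and $\Delta_{-v}$ can be identified with the octonions $\mathbb O$ so that $e\in v^\perp$ acts by $(y,z)\mapsto(\bar ez,ey)$. Any prescribed unit vector of $\Delta_v$ can be taken to be $1$.

### The Killing superalgebra

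The following results are in [GP, FMP]; see also [FS1].

* If $\varepsilon$ is a Killing spinor, then $K=\kappa(\varepsilon,\varepsilon)$ is a Killing vector field preserving $F$. These fields span a Lie algebra $\mathfrak g$.
* The formula $\mathcal L_K\varepsilon=\nabla_K\varepsilon-\sigma(\nabla K)\varepsilon$ defines a representation of $\mathfrak g$ on Killing spinors, and $\kappa$ is equivariant. Here $\nabla K$ is the map $v\mapsto\nabla_vK$.
* Every Killing spinor satisfies $\mathcal L_{\kappa(\varepsilon,\varepsilon)}\varepsilon=0$.

By (2),

$$\nabla_v\kappa(\varepsilon,\varepsilon)=2\kappa(\beta_v\varepsilon,\varepsilon). \tag{4}$$

**From now on $N\ge27$.** Fix $o\in M$ and identify $T_oM$ with $V$. Let $S'\subset S$ be the space of values of Killing spinors at $o$. It has codimension at most 5.

The kernel of every null vector meets $S'$ nontrivially. By (3), $\kappa(S',S')$ therefore spans $V$. So $\mathfrak g$ is locally transitive, which is the homogeneity theorem of [FH]. Its isotropy algebra
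$$\mathfrak h=\{(\nabla K)_o:K\in\mathfrak g,\ K_o=0\}\subset\mathfrak{so}(V)$$
preserves $S'$ and $F_o$. Every $\mathfrak h$-invariant tensor at $o$ extends uniquely to a $\mathfrak g$-invariant tensor field near $o$. Identities between invariant fields may be checked at $o$.

With $R(v,w)=[\nabla_v,\nabla_w]-\nabla_{[v,w]}$, the curvature of $D$ is

$$\mathcal R(v,w)=\sigma(R(v,w))-(\nabla_v\beta)_w+(\nabla_w\beta)_v+[\beta_v,\beta_w]. \tag{5}$$

It annihilates $S'$, so it has rank at most 5. Sections 3–7 prove that $\mathcal R=0$ at the arbitrary point $o$.

If $\sigma(A)S'=0$, then $A$ annihilates $\kappa(S',S')$. Thus

$$\text{a bivector that annihilates }S'\text{ is zero.} \tag{6}$$

In particular, if $F_o=0$, then $F=0$ near $o$ and $\mathcal R=0$.

## 3. Linear algebra

**Lemma 1.**

(a) *A nonzero bivector on $E$ has rank at least 8 on $\Delta$. If its rank is 8, it equals $t(e_1e_2+e_3e_4)$ in some orthonormal basis, and its kernel is the $+1$ eigenspace of $e_1e_2e_3e_4$.*

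(b) *A nonzero 3-form on $E$ has rank at least 4 on $\Delta$.*

*Proof.* (a) Write the bivector as $\sum_{j=1}^4a_je_{2j-1}e_{2j}$ with $a_1\ne0$. Its eigenvalues are the 16 numbers $i(\pm a_1\pm a_2\pm a_3\pm a_4)$. Two that differ only in the first sign cannot both vanish. If eight vanish, then $(\pm a_2\pm a_3\pm a_4)^2=a_1^2$ for all signs, which gives the normal form. Finally, $(e_1e_2+e_3e_4)^2=2(e_1e_2e_3e_4-1)$.

(b) A 3-form is skew and orthogonal to all bivectors. If it had rank 2, it would equal $\chi\psi^T-\psi\chi^T$ with $\chi,\psi$ nonzero and orthogonal. Then $\psi$ would be orthogonal to $\mathfrak{spin}(9)\chi=\chi^\perp$, which is impossible. ∎

**Lemma 2.** *Let $T=T_0+T_1$ have rank at most $r$, with $T_0\perp T_1$. Suppose the $r$ largest eigenvalues of $T_0^TT_0$ have sum at most $c\operatorname{tr}T_0^TT_0$. Then $\|T_0\|^2\le c\|T\|^2$.*

*If $r=4$ and $T_0\in\operatorname{End}S$ is a bivector on $e_0^\perp$, one may take $c=\frac12$.*

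*Proof.* Let $P$ be the orthogonal projection onto the image of $T$. Then
$$\|T_0\|^2=\langle PT_0,T\rangle\le\|PT_0\|\,\|T\|\le\sqrt c\,\|T_0\|\,\|T\|.$$
A bivector on $e_0^\perp$ has the 32 eigenvalues $i(\pm a_1\pm\dots\pm a_5)$, with $a_1\ge\dots\ge a_5\ge0$. The four largest squared moduli have sum
$$4(a_1+\dots+a_4)^2+4a_5^2\le16\textstyle\sum a_j^2,$$
and all of them have sum $32\sum a_j^2$. ∎

The next lemma applies both to $E$ acting on $\Sigma=\Delta$ and to $e_0^\perp$ acting on $\Sigma=S$. For a unit vector $v$ and a subspace $U\subset\Sigma$, write
$$\Sigma_v=\ker(v-1),\qquad U_v=U\cap\Sigma_v,\qquad \pi_v=\tfrac12(1+v).$$
Call $v$ *generic* if $\dim U_v$ is minimal.

**Lemma 3.** *Let $v(t)$ be a curve of unit vectors with $v(0)=v$ and $\dot v(0)=2e$. Every smooth curve $y(t)\in\Sigma_{\pm v(t)}$ satisfies*
$$\pi_{\mp v}\dot y(0)=\pm ey(0).$$
*If $v$ is generic, each $y\in U_v$ is the initial point of a smooth curve $y(t)\in U_{v(t)}$.*

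*Proof.* For the first claim, differentiate $v(t)y(t)=\pm y(t)$. Near a generic point the spaces $U_v$ have constant dimension, so they form a smooth vector bundle. ∎

**Lemma 4.** *Let $U\subset\Delta$ have dimension at least 11, and let $Z:U\to\Delta$ be linear.*

(a) *If $ZU_v\subset\Delta_v$ for all unit $v$, then $Z$ is a scalar multiple of the inclusion.*

(b) *If $ZU_v\subset\Delta_{-v}$ for all unit $v$, then $Z=0$.*

(c) *If $q(Z\chi,\chi)=0$ on $U$, then $Z=0$.*

(d) *If $q(Z\chi,\psi)=q(\chi,Z\psi)$ on $U$, then $Z$ is a scalar multiple of the inclusion.*

*Proof.* Each $U_v$ has dimension at least 3, and $U$ is the union of the $U_v$. We use the octonion model with $1\in U_v$.

(a) Take $v$ generic. The map $\pi_{-v}Z$ vanishes on $U_v$, so it equals $Z_1\pi_{-v}$ for a linear map $Z_1$. Apply Lemma 3 to $y(t)$ and to $Zy(t)$. This gives
$$Z_1(ey)=e\,Z(y)\qquad(e\in\mathbb O,\ y\in U_v).$$
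Put $c=Z(1)$. Taking $y=1$ gives $Z_1(e)=ec$, and then $e=1$ gives $Z(y)=yc$. Hence $(ey)c=e(yc)$ for all $e$.

Suppose $c$ is not real, and choose $y\in U_v$ outside $\operatorname{span}(1,c)$. Then $y$ and $c$ generate a quaternion subalgebra and do not commute. For $e\neq0$ orthogonal to that subalgebra, $(ey)c=e(cy)\ne e(yc)$, a contradiction.

So $c$ is real and $(Z-c)U\subset\Delta_v$. For $w\ne v$ it follows that $(Z-c)U_w\subset\Delta_v\cap\Delta_w=0$. Thus $Z=c$.

(b) For generic $v$ we now have $\pi_vZ=Z_1\pi_{-v}$, and Lemma 3 gives $Z_1(ey)=-\bar e\,Z(y)$. With $c=Z(1)$ we obtain
$$Z_1(e)=-\bar ec,\qquad Z(y)=\bar yc,\qquad (\bar y\bar e)c=\bar e(\bar yc).$$
Choose a nonreal $y\in U_v$ and a quaternion subalgebra containing $y$ and $c$. Taking $e$ in that subalgebra and not commuting with $y$ forces $c=0$. Hence $ZU\subset\Delta_{-v}$. For $w\neq v$ we get $ZU_w\subset\Delta_{-v}\cap\Delta_{-w}=0$, so $Z=0$.

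(c) For $0\ne\chi\in U_v$, the vectors $e\chi$ with $e\perp v$ fill $\Delta_{-v}$. So $Z\chi\in\Delta_v$. By (a), $Z$ is scalar, and the scalar is zero because $q(\chi,\chi)\neq0$.

(d) For $y\in U_v$ put $z(y)=\pi_{-v}Zy$. The $v^\perp$-component of the hypothesis reads $z(y)\bar y'=z(y')\bar y$. With $c=z(1)$, this gives $z(y)=c\bar y$ and $(c\bar y)\bar y'=(c\bar y')\bar y$.

Choose orthonormal imaginary $y,y'\in U_v$. Their right multiplications anticommute and are invertible, so $c=0$. This holds for every $v$, so (a) applies. ∎

**Proposition 5.** *Let $S'\subset S$ have dimension at least 27, and let $n_0\neq 0$ be a null vector. Suppose that linear maps $Z:S'\to S$ and $B:V\to V$ satisfy*
$$2\kappa(Zs,s)-B\kappa(s,s)\in\mathbb Rn_0\qquad(s\in S').$$
*Then $Z=(\sigma(A)+\lambda)|_{S'}$ for some $A\in\mathfrak{so}(V)$ and $\lambda\in\mathbb R$.*

*Proof.* **Step 1: reduction to $B=0$.** Let $n\ne0$ be a complex null vector orthogonal to $n_0$. All nonzero complex null vectors are conjugate under the complex spin group. So by (3), $\ker n\subset S_{\mathbb C}$ has dimension 16, and on it $\kappa(s,s)$ is $n$ times a nondegenerate quadratic form.

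The space $S'_{\mathbb C}\cap\ker n$ has dimension at least $11>8$, so it contains an $s$ with $\kappa(s,s)=n$. Since $ns=0$, pairing the hypothesis with $n$ gives $\langle Bn,n\rangle=0$.

The quadratic form $\langle v,v\rangle$ is irreducible on the complexification of $n_0^\perp$. Therefore
$$\langle Bv,v\rangle=2\lambda\langle v,v\rangle+\langle n_0,v\rangle\ell(v)$$
for a real number $\lambda$ and a real linear form $\ell$. Thus $B=A+2\lambda+n_0\otimes\ell$ with $A\in\mathfrak{so}(V)$. Subtracting $\sigma(A)+\lambda$ from $Z$, we may assume that $\kappa(Zs,s)\in\mathbb Rn_0$ on $S'$. We must show that $Z=0$.

**Step 2: null spinors.** Let $n$ be a real null vector not proportional to $n_0$. We claim that

$$\kappa(Zs,s)=0\quad\text{and}\quad nZs=0\qquad\text{for }s\in S'\cap\ker n. \tag{7}$$

The first equation holds because $\kappa(Zs,s)\perp n$ and $\langle n_0,n\rangle\ne0$. For the second, choose a null frame with $\eta$ proportional to $n$. On $S'\cap\Delta$ write $Z=Z_0+\xi Z_1$, with $Z_0,Z_1$ valued in $\Delta$. By (3), $q(\chi,Z_1\chi)=0$. Lemma 4(c) gives $Z_1=0$.

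**Step 3: chiral spinors.** Let $z\in e_0^\perp$ be a unit vector. The vectors $x\in\{e_0,z\}^\perp$ act on $S_z$ by the symmetric operators $e_0x$. This makes $S_z$ a copy of $\Delta$. In this copy $\Delta_v=S_z\cap\ker(e_0+v)$, and $q$ is the $\{e_0,z\}^\perp$-component of $\kappa$.

Let $U=S'\cap S_z$, which has dimension at least 11. Equations (7) hold on $U_v$ with $n=e_0+v$, except possibly for one value of $v$. By continuity, $\kappa(Zs,s)=0$ and $\kappa(s,s)Zs=0$ on all of $U$.

The first equation gives $q(\pi_zZs,s)=0$, so $\pi_zZ|_U=0$ by Lemma 4(c). Thus $e_0Z$ maps $U$ into $S_z$. Since $e_0$ anticommutes with $e_0v$, the second equation says that $e_0ZU_v\subset\Delta_{-v}$. By Lemma 4(b), $Z$ vanishes on $S'\cap S_z$.

**Step 4: these spinors span $S'$.** Let $S''$ be the span of all the spaces $S'\cap S_z$. Take $z$ generic and put $U=S'\cap S_z$. By Lemma 3, $\pi_{-z}S''$ contains $eU$ for every $e\in\{e_0,z\}^\perp$.

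These spaces span $S_{-z}$. Indeed, if $0\neq t\in S_{-z}$ were orthogonal to all of them, the vectors $et$ would form a 9-dimensional subspace of $S_z$ orthogonal to $U$. This is impossible, since $9+11>16$.

Hence $\dim S''\ge16+\dim U\ge\dim S'$. So $S''=S'$ and $Z=0$. ∎

## 4. The isotropy algebra

**Proposition 6.**

(a) *If $X\in V$ and $\mathfrak hX$ is contained in a null line, then $\mathfrak hX=0$.*

(b) *If $\mathfrak hX=0$, the invariant extension of $X$ is a Killing field of constant length, and*

$$\big(\beta_X-\sigma(\nabla X)\big)S'=0. \tag{8}$$

*Proof.* (a) Modulo the null line, $(\nabla_XK)_o$ depends only on $K_o$, for $K\in\mathfrak g$. By (4), Proposition 5 applies to $Z=\beta_X|_{S'}$. Therefore $\nabla_XK=(A+2\lambda)K$ at $o$, first for $K=\kappa(\varepsilon,\varepsilon)$ and then for all $K\in\mathfrak g$. In particular, $K_o=0$ implies $(\nabla_XK)_o=0$.

(b) Assume $X\ne0$. The length is constant by transitivity. Invariance means $\nabla_XK=\nabla_KX$, so
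$$2\kappa(\beta_Xs,s)=(\nabla X)\kappa(s,s)\qquad(s\in S').$$
By Proposition 5, the operator $T=\beta_X-\sigma(A)-\lambda$ annihilates $S'$, for some $A$ and $\lambda$. Then $\nabla X=A+2\lambda$ at $o$. It remains to show that $\lambda=0$.

Constant length gives $AX=2\lambda X$. If $X$ is not null, pairing with $X$ gives $\lambda=0$. Otherwise we may take $X=\xi$. Write
$$F=\eta\wedge\alpha+\xi\wedge\eta\wedge a+\Phi+12\,\xi\wedge\theta,$$
where $\alpha,a,\Phi,\theta$ are forms on $E$ of degrees $3,2,4,3$. Then

$$\beta_\xi=\tfrac16\alpha-\tfrac1{12}\tau\alpha-\xi\big(\tfrac16a+\tfrac1{12}\Phi\big). \tag{9}$$

Since $A\xi=2\lambda\xi$, we have $\sigma(A)\in\lambda\tau+\Lambda^2E+\xi\wedge E$. So $T$ acts on $\xi\Delta$ as $-2\lambda$ plus a skew operator. If $\lambda\ne0$, then $T$ has rank at least 16, a contradiction. ∎

**Corollary 7.** *Either $\mathfrak h$ fixes a nonzero timelike or null vector, or it preserves an orthogonal splitting $V=V_1\oplus V_2$ with $V_1\cong\mathbb R^{1,m}$, $m\ge2$, and contains $\mathfrak{so}(V_1)$.*

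*Proof.* If $\mathfrak h$ preserves a null line, it fixes that line pointwise by Proposition 6(a). Otherwise every invariant subspace is nondegenerate. Then $V$ is an orthogonal sum of irreducible subspaces, and exactly one of them, $V_1$, is not spacelike.

If $\dim V_1=1$, a timelike vector is fixed. Dimension 2 would give an invariant null line. If $\dim V_1\ge3$, we use the theorem of Di Scala and Olmos [DO] that an irreducible subalgebra of $\mathfrak{so}(1,m)$ is the whole algebra. Thus $\mathfrak h$ surjects onto the simple noncompact algebra $\mathfrak{so}(V_1)$. Some simple ideal of a Levi factor of $\mathfrak h$ maps isomorphically onto it. That ideal maps trivially to the compact algebra $\mathfrak{so}(V_2)$. ∎

## 5. Isotropy containing a Lorentz algebra

**Proposition 8.** *In the second case of Corollary 7, $\mathcal R=0$.*

*Proof.* If $m\ge4$, restrict to $\mathfrak{so}(1,4)=\mathfrak{sp}(1,1)$. The module $S$ is then a sum of irreducible modules of real dimension 8. Since $S'$ is invariant and has codimension at most 5, $S'=S$. So assume $m\in\{2,3\}$.

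Extend $V_1$ and $V_2$ to invariant distributions. For a section $Y$ of $V_1$, the expression $\operatorname{pr}_{V_2}\nabla_vY$ is an invariant tensor in $v$ and $Y$. By $\mathfrak{so}(V_1)$-invariance it equals $\langle v,Y\rangle X$, where $X\in V_2$ is fixed by $\mathfrak h$. The field $X$ is Killing by Proposition 6. Hence
$$0=\langle\nabla_YX,Y\rangle=-\langle X,\nabla_YY\rangle=-|X|^2\langle Y,Y\rangle,$$
and $X=0$. So both distributions are parallel and $M$ is locally a product. By invariance, the Lorentzian factor has constant curvature.

Invariance also gives
$$F=\mathrm{vol}_1\wedge y+\Phi,\qquad y\in\Lambda^{3-m}V_2,\quad\Phi\in\Lambda^4V_2.$$
Each $\nabla_vF$ has the same shape, because the splitting is parallel. Since $\nabla F$ is $\mathfrak{so}(V_1)$-invariant, it follows that $\nabla_vF=0$ for $v\in V_1$.

By (1), $\operatorname{Ric}=-\mu g$ on $V_1$, where $\mu=\frac13|y|^2+\frac16|\Phi|^2$. So the sectional curvature of that factor is $-\mu/m$. Choose the frame with $e_0,\dots,e_m\in V_1$. Then (5) gives

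$$[\beta_{e_0},\beta_{e_1}]=\pm\frac{\mu}{2m}e_0e_1\quad\text{on }S'. \tag{10}$$

*The case $m=2$.* We have
$$\|\beta_{e_0}\|^2=\|\beta_{e_1}\|^2=\tfrac1{36}|y|^2+\tfrac1{144}|\Phi|^2\le\tfrac\mu{12}.$$
Evaluate (10) on $s$, pair with $e_0e_1s$, and sum over an orthonormal basis of $S'$. The Cauchy–Schwarz inequality yields
$$\tfrac14N\mu\le64\,\|\beta_{e_0}\|\,\|\beta_{e_1}\|\le\tfrac{16}3\mu.$$
Since $N\ge27$, we get $\mu=0$. Thus $F=0$ and $\mathcal R=0$.

*The case $m=3$.* Here $y$ is a constant, and $\beta_v=v(\frac y6\mathrm{vol}_1-\frac1{12}\Phi)$ for $v\in V_1$. Hence
$$[\beta_{e_0},\beta_{e_1}]=2e_0e_1\big(\tfrac1{36}y^2+\tfrac1{144}\Phi^2\big).$$
The operator in parentheses is positive semidefinite, so by (10) it equals $\mu/12$ on $S'$. This says that $\Phi^2=2|\Phi|^2$ on $S'$. But $\Phi^2\ge0$ and $\operatorname{tr}\Phi^2=32|\Phi|^2$. Since $N>16$, we get $\Phi=0$.

Now $F=y\,\mathrm{vol}_1$ is parallel, and $\beta_v$ is a multiple of $v\,\mathrm{vol}_1$ for $v$ in either factor. So every $[\beta_v,\beta_w]$ is a bivector, and hence so is every $\mathcal R(v,w)$. By (6), $\mathcal R=0$. ∎

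## 6. Isotropy fixing a timelike or null vector

We use Bochner's identities for a Killing field $X$. First, $\nabla^a\nabla_aX=-\operatorname{Ric}(X)$. Second, if $X$ has constant length, then $\operatorname{Ric}(X,X)=-\operatorname{tr}\big((\nabla X)^2\big)$. Note also that $-\operatorname{tr}A^2=8\|\sigma(A)\|^2$ for $A\in\mathfrak{so}(e_0^\perp)$.

**Proposition 9.** *If $\mathfrak h$ fixes a timelike vector, then $F=0$ near $o$, and so $\mathcal R=0$.*

*Proof.* Take $X=e_0$ and write $F=e_0\wedge\alpha+\Phi$, with $\alpha,\Phi$ forms on $e_0^\perp$. By Proposition 6, $A=\nabla X$ lies in $\mathfrak{so}(e_0^\perp)$. Bochner's identity, (1) and (2) give
$$\|\sigma(A)\|^2=\tfrac1{24}|\alpha|^2+\tfrac1{48}|\Phi|^2,\qquad \|\beta_X\|^2=\tfrac1{36}|\alpha|^2+\tfrac1{144}|\Phi|^2.$$
The matrix $\beta_X-\sigma(A)$ is skew, so by (8) it has rank at most 4. Also $\beta_X\perp\sigma(A)$, since $\beta_X$ has degrees 3 and 5. Lemma 2 gives $\|\sigma(A)\|\le\|\beta_X\|$. Hence $\alpha=\Phi=0$. ∎

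**Proposition 10.** *If $\mathfrak h$ fixes a null vector $\xi\neq0$, then its invariant extension is parallel, and $F=12\,\xi\wedge\theta$ with $\theta\in\Lambda^3(\xi^\perp/\mathbb R\xi)$.*

*Proof.* Change the sign of $\xi$ if necessary and use the notation of (9). By Proposition 6, $\nabla\xi$ is skew and annihilates $\xi$. So
$$\sigma(\nabla\xi)=\rho-\tfrac12\xi x,\qquad\rho\in\Lambda^2E,\quad x\in E.$$
Bochner's identity and (1) give $8\|\rho\|^2=\frac12|\alpha|^2$.

The operator in (8) is block triangular for $S=\Delta\oplus\xi\Delta$. Its block diagonal part is $\frac16\alpha-\frac1{12}\tau\alpha-\rho$. This part has rank at most 5 and is skew, so it has rank at most 4. Lemma 2 gives
$$\tfrac1{16}|\alpha|^2=\|\rho\|^2\le\big(\tfrac1{36}+\tfrac1{144}\big)|\alpha|^2.$$
Hence $\alpha=0$ and $\rho=0$. We now have

$$\nabla_v\xi=\langle\xi,v\rangle x-\langle x,v\rangle\xi. \tag{11}$$

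Since $\xi\wedge x$ is $\mathfrak h$-invariant, $\mathfrak hx\subset\mathbb R\xi$. By Proposition 6, $x$ is fixed by $\mathfrak h$ and extends to an invariant Killing field. So (11) holds near $o$.

The Killing fields $\xi$ and $x$ are orthogonal, so $\nabla_\xi x=-\nabla_x\xi=|x|^2\xi$. Both are divergence free. Taking the divergence of (11) therefore gives $\operatorname{Ric}(\xi)=-2|x|^2\xi$. Comparing $\operatorname{Ric}(\xi,\eta)$ with (1), we find

$$\tfrac13|a|^2+\tfrac16|\Phi|^2=2|x|^2. \tag{12}$$

The operator in (8) is now $\xi(\frac12x-\frac16a-\frac1{12}\Phi)$, a sum of three orthogonal terms. The matrix $(\xi x)^T\xi x$ is $|x|^2$ times a projection of rank 16. Lemma 2 with $c=5/16$, followed by (12), gives
$$\tfrac14|x|^2\le\tfrac5{16}\big(\tfrac14|x|^2+\tfrac1{36}|a|^2+\tfrac1{144}|\Phi|^2\big)\le\tfrac5{16}\cdot\tfrac5{12}|x|^2.$$
So $x=0$. By (12), $a=\Phi=0$. ∎

## 7. Plane waves

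We now prove $\mathcal R=0$ in the situation of Proposition 10. The *screen bundle* $\xi^\perp/\mathbb R\xi$ inherits a connection from $\nabla$. We identify its fibre at $o$ with $E$.

### 7.1 The curvature equation

For $x\in E$ and $\chi,\psi\in\Delta$, formula (2) gives

$$\beta_\xi=0,\qquad\beta_\eta(\chi+\xi\psi)=\theta\chi-3\xi\theta\psi,\qquad\beta_x(\chi+\xi\psi)=-\tfrac12\xi(x\theta+3\theta x)\chi. \tag{13}$$

All operators $\mathcal R(v,w)$ preserve $\xi\Delta$. The ranks of their two diagonal blocks have sum at most 5. Let $\rho(v,w)\in\Lambda^2E$ be the screen part of $\sigma(R(v,w))$.

For $v,w\in\xi^\perp$, both diagonal blocks of $\mathcal R(v,w)$ equal $\rho(v,w)$. This vanishes by Lemma 1(a).

For $v\in\xi^\perp$, the diagonal blocks of $\mathcal R(\eta,v)$ are
$$\rho(\eta,v)+\nabla_v\theta\qquad\text{and}\qquad\rho(\eta,v)-3\nabla_v\theta.$$
The bivector $\rho(\eta,v)$ is a linear combination of these, so it has rank at most 5 and vanishes. Then $\nabla_v\theta$ has rank at most 2 and vanishes by Lemma 1(b).

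So the screen bundle is flat. By the symmetries of $R$, its only remaining components are
$$\sigma(R(\eta,x))=\tfrac12\xi\,\Omega(x),$$
where $\Omega\in\operatorname{End}E$ is symmetric. Equation (1) gives

$$\operatorname{tr}\Omega=\operatorname{Ric}(\eta,\eta)=72|\theta|^2. \tag{14}$$

Put $\theta'=\nabla_\eta\theta$. By (5) and (13), the only possibly nonzero components of $\mathcal R$ are $\mathcal R(\eta,x)(\chi+\xi\psi)=\frac12\xi\,\Xi(x)\chi$, where

$$\Xi(x)=\Omega(x)+x\theta'+3\theta'x+x\theta^2+6\theta x\theta+9\theta^2x. \tag{15}$$

This is the usual integrability operator for plane waves; compare [GH, BMO]. We must show that $\Xi=0$.

Let $U$ be the projection of $S'$ to $\Delta$, and let $W$ be its orthogonal complement in $\Delta$. Then
$$\dim U\ge11,\qquad\dim W\le5,\qquad\Xi(x)U=0.$$
A symmetric or skew operator that annihilates $U$ has image in $W$.

With $Z=\theta'-2\theta^2$ we have $\Xi(x)-\Xi(x)^T=4(xZ-Z^Tx)$. This vanishes as a bilinear form on $U$. By Lemma 4(d), $Z|_U$ is a scalar $2\lambda$. Putting $Q=\theta^2+\lambda$, we obtain

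$$\theta'\chi=2Q\chi\qquad(\chi\in U). \tag{16}$$

Since $\theta'$ is skew and $Q$ is symmetric, both vanish as bilinear forms on $U$. In particular, $|\theta\chi|^2=\lambda|\chi|^2$ on $U$. After rescaling $\xi$, we may assume $\lambda\in\{0,1\}$.

### 7.2 A Lie superalgebra with compact even part

Each $K\in\mathfrak g$ commutes with the parallel field $\xi$, so $c_K=\langle K,\xi\rangle$ is constant and $c_{[K,K']}=0$. The Lie derivative along $K$ acts on parallel sections of the flat screen bundle by minus the screen part of $\nabla K$. Let $r_K\in\mathfrak{spin}(9)$ be the corresponding bivector.

The map $K\mapsto(c_K,r_K)$ is a homomorphism to $\mathbb R\oplus\mathfrak{spin}(9)$. Let $\mathfrak k$ be its image, and put
$$\mathfrak k_0=\mathfrak k\cap\mathfrak{spin}(9),\qquad\mathfrak s=[\mathfrak k,\mathfrak k]\subset\mathfrak k_0.$$
The Lie algebra $\mathfrak k$ is compact, so it is the sum of its centre and the semisimple algebra $\mathfrak s$.

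By (13), the action on Killing spinors descends to $U$, where $(c,r)\in\mathfrak k$ acts by the skew operator $c\theta+r$. The equation $\mathcal L_KF=0$ becomes

$$c\theta'+[r,\theta]=0. \tag{17}$$

Let $\varepsilon$ be a Killing spinor with $\varepsilon_o=\chi+\xi\psi$. By (3), (4) and (13), the image of $\kappa(\varepsilon,\varepsilon)$ in $\mathfrak k$ depends only on $\chi$. It is

$$\{\chi,\chi\}=(|\chi|^2,r_\chi),\qquad [r_\chi,x]=-q\big(\chi,(x\theta+3\theta x)\chi\big). \tag{18}$$

Polarizing, we get a symmetric equivariant bracket $U\times U\to\mathfrak k$. Its values span $\mathfrak k$, and

$$\{\chi,\chi\}\cdot\chi=0\qquad(\chi\in U). \tag{19}$$

**Proposition 11.** $QU=0$, *and hence* $\theta'U=0$.

*Proof.* If $\lambda=0$, then $\theta U=0$ and the claim is clear. Assume $\lambda=1$.

**Case 1: the space $E_0\subset E$ of $\mathfrak k_0$-fixed vectors is nonzero.**

Choose a central element $(1,-f)\in\mathfrak k$. The map $z\mapsto\dot z=[f,z]$ is skew and preserves $E_0$. Since $r_\chi+|\chi|^2f\in\mathfrak k_0$, formula (18) gives, for $z\in E_0$ and $\chi\in U$,
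$$q\big(\chi,(z\theta+3\theta z)\chi\big)=|\chi|^2\dot z=q(\chi,\dot z\chi).$$
By Lemma 4(c), $z\theta+3\theta z-\dot z$ annihilates $U$. For unit $z$, so does the skew operator
$$T_z=\theta+3z\theta z-z\dot z.$$

For $\chi\in U_z$ this says $(1+3z)\theta\chi=-\dot z\chi\in\Delta_{-z}$. Hence $2\theta\chi=\dot z\chi$, and $|\dot z|=2$. So $z\mapsto\frac12\dot z$ is an orthogonal complex structure on $E_0$.

Choose orthonormal $z_1,z_2\in E_0$ with $\dot z_1=2z_2$ and $\dot z_2=-2z_1$, and put $J=z_1z_2$. Write
$$\theta=Jy+z_1a_1+z_2a_2+\phi,$$
where $y$, $a_i$ and $\phi$ are forms on $\{z_1,z_2\}^\perp\subset E$ of degrees 1, 2 and 3. Put $p_\pm=z_1a_1\pm z_2a_2$. The skew operators
$$\tfrac16(T_{z_1}-T_{z_2})=p_-,\qquad T:=\tfrac12(T_{z_1}+T_{z_2})=4Jy+p_+-2\phi-2J$$
annihilate $U$, so their images lie in $W$.

Suppose $p_-\ne0$. Its image has dimension at least 4 by Lemma 1(b). The image is $J$-invariant, because $p_-$ anticommutes with $J$. Thus $\dim(W+JW)\le6$. Now $p_+=\frac12(T+JTJ)$ also has image in $W+JW$. So $p_++p_-=2z_1a_1$ and $p_+-p_-=2z_2a_2$ have rank at most 6. By Lemma 1(a), $a_1=a_2=0$, a contradiction.

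Therefore $p_-=0$, that is, $a_1=a_2=0$. Next, $T+z_1Tz_1=8Jy$ has rank at most 10, so $y=0$. Thus $\theta=\phi$ commutes with $J$, and $T=-2(\theta+J)$. For $\chi\in U$ we get $\theta\chi=-J\chi$, and so $\theta^2\chi=J^2\chi=-\chi$. This proves $QU=0$.

**Case 2: $\mathfrak k_0$ fixes no nonzero vector of $E$.**

Then it fixes no nonzero spinor $\chi\in\Delta$, since it would fix $q(\chi,\chi)$. We suppose $QU\ne0$ and derive a contradiction.

*A small invariant subspace.* Let $P$ be the orthogonal projection onto $U$, and put $\theta_U=P\theta|_U$. Each operator $c\theta+r$ with $(c,r)\in\mathfrak k$ is skew and preserves $U$, so it commutes with $P$. By (17) and $P\theta'P=0$, it commutes with $\theta_U$ on $U$.

Since $\theta$ is isometric on $U$,
$$U^0:=\{\chi\in U:\theta\chi\in U\}=\ker(\theta_U^2+1).$$
This space is $\mathfrak k$-invariant, has even dimension, and is annihilated by $Q$. Let $U^1$ be its orthogonal complement in $U$. The map $(1-P)\theta$ embeds $U^1$ in $W$, so $\dim U^1\le5$.

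Choose a $\mathfrak k$-irreducible subspace $Y\subset U^1$ with $QY\ne0$. We claim:

$$\dim Y\le2,\quad\text{or}\quad Y\cong\mathbb C^2\text{ and the image of }\mathfrak s\text{ in }\mathfrak{so}(Y)\text{ is }\mathfrak{su}(2). \tag{20}$$

If $\mathfrak s$ acts trivially on $Y$, then $\dim Y\le2$. Otherwise $Y$ has no $\mathfrak s$-fixed vectors. Nontrivial real representations of $\mathfrak s$ have dimension at least 3, so $Y$ is then $\mathfrak s$-irreducible.

Let $\Delta^-$ be the sum of the negative eigenspaces of $Q=\theta^2+1$. The quadratic form of $Q$ vanishes on $U$, so $\Delta^-\cap U=0$ and $\dim\Delta^-\le5$. For the same reason, any $\chi\in U$ orthogonal to $\Delta^-$ lies in $\ker Q$. The orthogonal projection $Y\to\Delta^-$ is therefore nonzero. It is $\mathfrak s$-equivariant by (17), hence injective.

On $\Delta^-$ the operator $\theta$ is skew and invertible. Its polar decomposition gives an $\mathfrak s$-invariant orthogonal complex structure. Since $\dim\Delta^-\le5$ and $\mathfrak s$ acts nontrivially, $\Delta^-\cong\mathbb C^2$ with $\mathfrak s$ acting as $\mathfrak{su}(2)$. This module is irreducible over $\mathbb R$, which proves (20).

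*The Jacobi identity.* Let $Y'$ be the orthogonal complement of $Y$ in $U$. For $\chi\in Y$ and $\psi\in Y'$, polarizing (19) gives
$$\{\psi,\psi\}\cdot\chi+2\{\psi,\chi\}\cdot\psi=0,\qquad\{\chi,\chi\}\cdot\psi+2\{\psi,\chi\}\cdot\chi=0.$$
In each equation one term lies in $Y$ and the other in $Y'$. So all four terms vanish.

For fixed $\psi$, it follows that $\langle\{\psi,\chi_1\}\cdot\chi_2,\chi_3\rangle$ is a 3-form on $Y$. If this form were nonzero, then $\dim Y=4$ and its contractions would span a copy of $\mathfrak{so}(3)$ that fixes a vector. Being perfect, this copy would lie in the image $\mathfrak{su}(2)$ of $\mathfrak s$. That is impossible, because nonzero elements of $\mathfrak{su}(2)$ are invertible on $\mathbb C^2$.

Thus $\{Y',Y\}$ and $\{Y',Y'\}$ act trivially on $Y$. The ideal $\mathfrak i$ spanned by $\{Y,Y\}$ therefore has the same image in $\mathfrak{so}(Y)$ as $\mathfrak k$. It acts trivially on $Y'$.

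*The contradiction.* If $\dim Y\le2$, then each $\{\chi,\chi\}$ with $0\neq\chi\in Y$ is skew on $Y$ and annihilates $\chi$, so it vanishes on $Y$. Then $\mathfrak k$ fixes $Y$ pointwise, which is excluded. So $\dim Y=4$.

If $\dim U^1=5$, the complement of $Y$ in $U^1$ is a line of fixed spinors, which is also excluded. Hence $Y=U^1$ and $Y'=U^0$. So $Y'$ has even dimension, and this dimension is at least 8.

The algebra $\mathfrak i'=[\mathfrak i,\mathfrak i]\subset\mathfrak{spin}(9)$ annihilates $Y'$ and acts on $Y$ as $\mathfrak{su}(2)$. By Lemma 1(a), each nonzero element of $\mathfrak i'$ has the form $t(e_1e_2+e_3e_4)$, with $Y'$ equal to the $+1$ eigenspace of $e_1e_2e_3e_4$. So the 4-plane $E_4=\operatorname{span}(e_1,\dots,e_4)$ is the same for all these elements, and $\mathfrak i'$ acts trivially on $E_4^\perp$.

The space $Y$ lies in the $-1$ eigenspace, and the vectors of $E_4$ exchange the two eigenspaces. Hence $q(Y,Y)\subset E_4^\perp$. Since $SU(2)$ is transitive on the unit sphere of $Y$, the unit vector $q(\chi,\chi)$ is the same for all unit $\chi\in Y$. As $\mathfrak k_0$ preserves $Y$, it fixes this vector. This contradicts the hypothesis of Case 2. ∎

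### 7.3 Vanishing of the curvature

Put $B=\frac16(\Omega-10\lambda)$. By Proposition 11, the equation $\Xi(x)U=0$ becomes

$$\Big(B(x)+\theta x\theta+\tfrac12(\theta'+3Q)x\Big)\chi=0\qquad(\chi\in U). \tag{21}$$

The operators $\theta'$ and $Q$ have image in $W$. Pairing (21) with $\chi$ gives the first of the following equations, and (14) gives the second:

$$q(\theta\chi,\theta\chi)=Bq(\chi,\chi)\quad(\chi\in U),\qquad\operatorname{tr}B=12|\theta|^2-15\lambda. \tag{22}$$

Every unit vector of $E$ equals $q(\chi,\chi)$ for some unit $\chi\in U$. If $\lambda=0$, then (22) gives $B=0$ and $\theta=0$. So $F_o=0$ and $\mathcal R=0$.

Let $\lambda=1$. By (22), the symmetric map $B$ is orthogonal. Let $E_\pm$ be its $\pm1$ eigenspaces, and put $d=\dim E_+$. Then $\operatorname{tr}B=2d-9$, so

$$|\theta|^2=\frac{d+3}6. \tag{23}$$

Let $\omega$ be the Clifford product of an orthonormal basis of $E_+$. It is an orthogonal operator, and $\omega x\omega^{-1}=(-1)^{d-1}B(x)$. By (22), $\omega^{-1}\theta$ maps $U_v$ into $\Delta_{(-1)^{d-1}v}$ for every unit $v$. This map is isometric. By Lemma 4(a) and (b), $d$ is odd and $\theta=\pm\omega$ on $U$. Absorb the sign into $\omega$.

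If $d\equiv1\pmod4$, then $\omega$ is symmetric and invertible. Its quadratic form would vanish on $U$, because $\theta$ is skew. This is impossible since $\dim U>8$.

So $d\in\{3,7\}$, the operator $\omega$ is skew, and $\omega^2=-1$. The difference $\delta=\theta-\omega$ is skew and annihilates $U$.

*The case $d=7$.* The volume element of $E$ acts as $\pm1$, so $\omega$ acts as a unit bivector. It is therefore orthogonal to $\theta$. By (23), $\|\delta\|^2=1+\frac53=\frac83$. Lemma 2 with $T_0=-\omega$ gives

$$1\le\frac{\operatorname{rank}\delta}{16}\cdot\frac83,\qquad\text{that is,}\qquad\operatorname{rank}\delta\ge6. \tag{24}$$

This contradicts $\delta U=0$.

*The case $d=3$.* For $x\in E_-$ and $\chi\in U$,
$$\theta x\theta\chi=\theta x\omega\chi=-\theta\omega x\chi=(1-\delta\omega)x\chi.$$
So (21) says that $C=\frac12(\theta'+3Q)-\delta\omega$ annihilates $E_-U$.

The set $E_-U$ spans $\Delta$. Indeed, a nonzero $w$ orthogonal to it would give a 6-dimensional subspace $E_-w\subset W$. Hence $C=0$.

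By (23), $\operatorname{tr}Q=16(1-|\theta|^2)=0$. Then $\operatorname{tr}C=0$ gives $\operatorname{tr}(\delta\omega)=0$. Since $Q=\delta^2+\delta\omega+\omega\delta$, we get $\operatorname{tr}\delta^2=0$, so $\delta=0$. Thus $\theta=\omega$ and $Q=0$, and $C=0$ gives $\theta'=0$. Finally,
$$\Xi(x)=6\big(B(x)+\omega x\omega\big)=0.$$

Together with Corollary 7 and Propositions 8–10, this proves:

**Proposition 12.** *If $N\ge27$, the connection $D$ is flat.* ∎

*Remark.* Michelson's wave [Mi, (3.1)] has $d=7$ and $\operatorname{rank}\delta=6$. It is an equality case of (24).

## 8. Quotients

It remains to show that $D$ has trivial monodromy. By Proposition 12 and [FP], $M$ is locally isomorphic to one of the simply connected symmetric backgrounds $M_0$ listed in Section 1. Local isometries of $M_0$ extend globally, so the universal cover of $M$ develops into $M_0$.

Each deck transformation gives an isometry of $M_0$ preserving $F$, the orientation and the time orientation, together with a lift to spinors. Let $\gamma$ be its action on the 32-dimensional space of Killing spinors of $M_0$. Since $N\ge27$, we have $\operatorname{rank}(\gamma-1)\le5$. We show that $\gamma=1$.

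In each case the group of such isometries is transitive with connected isotropy, and is therefore connected. The isotropy groups are, respectively, $SO_0(1,10)$, $SO_0(1,3)\times SO(7)$, $SO_0(1,6)\times SO(4)$ and $(SO(3)\times SO(6))\ltimes\mathbb R^9$.

**Minkowski space.** Here $\gamma$ lies in the spin group. It fixes $\kappa(S',S')$, which spans $V$. So $\gamma=\pm1$, and hence $\gamma=1$.

**$AdS_4\times S^7$ and $AdS_7\times S^4$.** The complexified Killing superalgebra is $\mathfrak{osp}(8|4)$. Thus $\gamma=a\otimes b$ on $\mathbb C^4\otimes\mathbb C^8$, with $a\in Sp(4,\mathbb C)$ and $b\in SO(8,\mathbb C)$.

If $a$ is not scalar, triangularizing $b$ shows that $\operatorname{rank}(\gamma-1)\ge8$. So we may take $a=1$, and then $\operatorname{rank}(b-1)\le1$. An orthogonal map with $\operatorname{rank}(b-1)=1$ is a reflection and has determinant $-1$. Hence $b=1$.

**The Kowalski-Glikman wave.** Here $\theta$ is the volume element of a 3-plane $E_+\subset E$, with orthogonal complement $E_-$. Using $\theta$ as complex structure, $\Delta=\mathbb C^2\otimes\mathbb C^4$ under $\mathrm{Spin}(3)\times\mathrm{Spin}(6)=SU(2)\times SU(4)$.

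Identify Killing spinors with their values at a point. By (13), the group generated by the Lie derivatives consists of maps of the form
$$\gamma=(1+L)\operatorname{diag}\big(e^{it}a\otimes b,\ e^{-3it}a\otimes b\big),\qquad L(\chi+\xi\psi)=\xi(p+x\theta)\chi,$$
with $p,x\in E$, $a\in SU(2)$ and $b\in SU(4)$.

One diagonal block of $\gamma-1$ has real rank at most 2. As above, this forces $a$ to be scalar. The real rank of that block is then divisible by 4, so it is zero. The other diagonal block of $\gamma$ is then the scalar $e^{\pm4it}$, which must also be 1. Thus $\gamma-1=L$.

Decomposing $p$ and $x$ along $E_+\oplus E_-$, we find
$$(p+x\theta)^T(p+x\theta)=|p|^2+|x|^2+2(p_+\wedge x_+)\theta+2(p_-\wedge x_-)\theta.$$
The last two terms are multiples of commuting involutions whose four joint eigenspaces each have dimension 4. So the eigenvalues are $|p|^2+|x|^2\pm u\pm w$ for some real $u,w$, with multiplicity 4 for each choice of signs. Unless $p=x=0$, at most two choices give zero, and then $\operatorname{rank}L\ge8$. Hence $L=0$.

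In every case $\gamma=1$. So $D$ has trivial holonomy and $N=32$. Michelson's background has $N=26$ [Mi], and the Theorem is proved. ∎
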